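\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
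\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{Being a global finite quotient is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14L30, 14B05, 14A20, 20F10, 03D35}
\keywords{Quotient singularity, local-to-global, undecidability, profinite completion}

\begin{document}

\begin{abstract}
We show that, in each dimension at least five, no algorithm can decide whether a projective variety with quotient singularities is globally the quotient of a smooth variety by a finite group. To prove this, we associate to every element $w$ of a finitely presented group a projective fivefold, singular only along two rational curves, which is a global quotient exactly when $w$ survives in some finite quotient of the group.
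\end{abstract}

\maketitle

\section{Introduction}

A variety in characteristic $0$ has \emph{quotient singularities} if it looks \'etale locally like $V/F$, with $V$ smooth and $F$ a finite group. We call it a \emph{global quotient} if the whole variety is of this form. The following question of Fulton, recorded in \cite[Question 1.1]{GS}, asks whether the two notions agree.

\begin{question}[Fulton's question]\label{q:fulton}
Is every variety with quotient singularities a global quotient?
\end{question}

Weaker statements hold in general. A quasiprojective variety with quotient singularities is the quotient of a smooth variety by a linear algebraic group \cite{EHKV}, and it has a finite cover by a smooth variety \cite{KV}. The difficulty is to make the cover Galois. Geraschenko and Satriano \cite{GS} did this for quasiprojective quotients by proper torus actions, and they characterized quotients by finite \emph{abelian} groups in terms of Weil divisors. Monahan \cite{Mon} then answered Question~\ref{q:fulton} affirmatively for quasiprojective horospherical varieties. Combined with his description of their quotient singularities, this gives a finite test, on the coloured fan, for being a global quotient.

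One would like such a test for all projective varieties. We prove that there is none.

\begin{theorem}[Undecidability of Fulton's question]\label{thm:undecidable}
Fix $n\geq5$. There is no algorithm which takes the equations of an $n$-dimensional projective variety over $\Qbar$ with quotient singularities and decides whether it is a global quotient.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:undecidable} implies a negative answer to Question~\ref{q:fulton}, and it also rules out any computable correction to the statement. No effectively checkable list of obstructions detects all counterexamples, and when $X=V/F$ there is no computable bound for the smallest possible order of $F$; see Corollary~\ref{cor:bounds}.
\end{remark}

\subsection{Encoding groups in varieties}

Let $\Gamma\subseteq\SL_2$ be the binary icosahedral group, and let $\rho$ be its standard representation. We let $\Gamma$ act on $\A^4=\rho\oplus\rho$. Theorem~\ref{thm:undecidable} follows from the next result.

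\begin{theorem}[Encoding theorem]\label{thm:encoding}
There is an algorithm which takes a finite presentation of a group $G$ and a word $w$ in its generators, and produces a projective fivefold $X=X_{G,w}$ over $\Qbar$ with the following properties.
\begin{enumerate}
\item The singular locus of $X$ consists of two disjoint smooth rational curves. Along them, $X$ is \'etale locally $\A^1\times\A^4/\Gamma$ and $\A^1\times\A^4/\{\pm1\}$, respectively.
\item $X$ is a global quotient if and only if $w$ has nontrivial image in some finite quotient of $G$.
\item If $X=V/F$ with $V$ smooth, then $G$ has an action on a set of at most $|F|$ elements in which $w$ acts nontrivially.
\end{enumerate}
\end{theorem}

The condition on $w$ in (2) is undecidable by work of Slobodskoi \cite{Slo}. In the form given by Bridson and Wilton \cite[Theorem 2.1]{BW}, there is a finitely presented group for which the set of words satisfying this condition is recursively enumerable but not recursive.

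Here is the idea of the proof. We put inside $X$ a union of projective planes with prescribed orbifold fundamental group $\pi$, and we attach the icosahedral curve to it by a ruled surface. A Galois cover $V\to X$ may be branched over an arbitrary divisor, so at first it seems to say nothing about $\pi$. However, the singularity forces a certain intermediate cover to be unramified along a copy of the curve. Since any two curves in a plane meet, the absence of ramification spreads from plane to plane, and we obtain a finite $\pi$-set.

For the converse, we arrange that the whole configuration contracts to a point. A finite quotient of $\pi$ then gives a cover near that point. We globalize it using the monodromy of a family of hypersurfaces with ADE singularities.

Several ingredients have precedents. Simpson \cite{Sim} and Kapovich--Koll\'ar \cite{KK} realized all finitely presented groups as fundamental groups of singular projective varieties and of links of singularities. Bogomolov and Katzarkov \cite{BK} extended local covers of surface quotient singularities algebraically. Level structures are a classical source of smooth Galois covers; see for instance \cite{Loo94}. Our vector bundle constructions adapt ideas of Gabber \cite{Gab}, de Jong \cite{dJ} and Mathur \cite{Mat}.

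\subsection{Open questions}

Our construction needs five dimensions, and it produces varieties about whose global geometry we know little. This leaves two questions.

\begin{question}
Is being a global quotient decidable in dimension three or four?
\end{question}

\begin{question}
Is it decidable for Fano varieties, or for Mori dream spaces?
\end{question}

\subsection{Fixed notation}

We work over $\Qbar\subseteq\C$, and topological notions refer to complex points. By spreading out and specializing, $X$ is a global quotient if and only if $X_\C$ is. In a presentation $X=V/F$ we may assume that $F$ acts faithfully. Reflections may have any finite order.

The group $\Gamma$ is perfect and has two generators. Its only nontrivial proper normal subgroup is $\{\pm1\}$, its proper subgroups have index at least $5$, and it acts freely on $\rho\setminus\{0\}$. We write $\mathbf1$ for the trivial representation and set
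\[
\tau:=\mathbf1\oplus\rho\oplus\rho .
\]

Stacks are separated Deligne--Mumford stacks of finite type, unless stated otherwise. Pushforward of coherent sheaves to the coarse space is exact and preserves cohomology. The stabilizer of a point acts on the Zariski tangent space and on the fibres of coherent sheaves. If $X$ has quotient singularities, then $\cX$ denotes its \emph{canonical stack} \cite{Vis}. This is the smooth stack with coarse space $X$ which agrees with $X$ in codimension one.

\section{Preliminaries}

\subsection{Covers along an icosahedral curve}

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $\Phi\subseteq\GL(T)$ be a finite group, and let $W$ be the subgroup generated by its reflections. Suppose that $\Phi/W\cong\Gamma$ acts by $\tau$ on the tangent space of $T/W$ at the origin. Then $\Phi=W\times\Gamma_0$, where $\Gamma_0\cong\Gamma$ acts on $T$ by $\tau$ and $W$ acts trivially on the summand $\rho\oplus\rho$.
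\end{proposition}

\begin{proof}
Write $T=T^W\oplus T_1\oplus\dots\oplus T_s$ and $W=\prod W_i$, with $W_i$ an irreducible reflection group on $T_i$. Correspondingly $\tau=T^W\oplus\bigoplus\tau_i$, where $\tau_i$ is the tangent space of $T_i/W_i$. The group $\Gamma$ permutes the $\tau_i$. A nontrivial orbit would consist of five lines spanning $\tau$. The central element $-1$ would preserve one of them, and so would act on all five by the same scalar. This is not how it acts on $\tau$.

Hence $\Phi$ preserves each $T_i$, and we get homomorphisms $\Gamma\to N_{\GL(T_i)}(W_i)/W_i$. Modulo scalars the target is cyclic, $S_3$ or $A_4$; see \cite[3.13]{BMM} and \cite[Section 3]{MM}. It is therefore solvable, and the homomorphisms are trivial. So $\Gamma$ acts trivially on $\bigoplus\tau_i$, which forces $\sum\dim T_i\leq1$. Moreover $\Phi$ and $W$ have the same image in $\GL(\bigoplus T_i)$. Take $\Gamma_0$ to be the kernel of this action.
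\end{proof}

\begin{proposition}[Intermediate cover]\label{prop:intermediate}
Let $X=V/F$ be a global quotient of dimension five. Let $C$ be a connected component of its singular locus along which $\cX$ has stabilizer $\Gamma$, acting by $\tau$. Then there is a finite flat representable morphism $f\colon\cX'\to\cX$ of degree at most $|F|$ such that:
\begin{enumerate}
\item the locus $B\subseteq\cX'$ where $f$ is not \'etale is the support of an effective Cartier divisor;
\item some connected component of $f^{-1}(C)$ is disjoint from $B$, and its points have stabilizer $\{\pm1\}\subseteq\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
By purity, $V\to X$ lifts to an $F$-invariant morphism $V\to\cX$. For an \'etale chart $U\to\cX$, the scheme $V_U:=V\times_\cX U$ is smooth, it is finite and flat over $U$, and $V_U/F=U$. The stabilizer in $F$ of a point of $V_U$ over $v\in V$ is the subgroup $W_v\subseteq F_v$ generated by reflections.

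For any subgroup $F'\subseteq F$, the quotients $V_U/F'$ glue to a finite flat morphism $f\colon\cX'\to\cX$. It is \'etale at the image of $v$ if and only if $W_v\subseteq F'$. Thus $B$ is the image of the union of those prime divisors of $V$ whose inertia group is not contained in $F'$. Taking the norm of a local equation of this union proves (1).

Let $\widetilde C\subseteq V$ be a connected component of the preimage of $C$. By Proposition~\ref{prop:rigid}, $\widetilde C$ is a smooth curve, and $F_v=W_v\times\Gamma_0$ for all $v\in\widetilde C$, where $\Gamma_0$ is the pointwise stabilizer of $\widetilde C$. Choose $F'$ to be the centralizer of $\Gamma_0$ in $F$. Then $F'\cap F_v=W_v\times\{\pm1\}$ for all $v\in\widetilde C$, which gives (2).
\end{proof}

\subsection{The stacky surface}\label{sec:surface}

Fix a finitely presented group $\pi$ and a homomorphism $\iota\colon\Gamma\to\pi$. We construct a two-dimensional stack $\cZ$ from these data.

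\subsubsection*{Step 1: The complex $K$}
Choose generators $g_1,\dots,g_m$ of $\pi$ such that $g_1,g_2$ are the images of two generators of $\Gamma$. Take a closed surface of genus $m$ with standard generators $a_i,b_i$, and send $a_i\mapsto g_i$ and $b_i\mapsto1$. Let $L$ be the graph formed by two disjoint simple curves and an arc joining them, chosen so that $\pi_1(L)$ is generated by $a_1,a_2$. Attach discs along immersed loops representing the $b_i$ and the relators of $\pi$. We put these loops in general position with respect to each other and to $L$.

After triangulating, we have a simplicial complex $K\supseteq L$ with $\pi_1(K)=\pi$. The link of each vertex is connected. Each edge of $K$ lies in two or three triangles, and each edge of $L$ lies in two. The vertices of $L$ have valence at most three in $L$, and we fix one, $p$, of valence two.

The surjection $\pi_1(L)\to\Gamma$ defines a connected $\Gamma$-cover $\widetilde L\to L$. Let $\widetilde K$ be the cone over $\widetilde L$, with apex $x$, and let $\tilde p\in\widetilde L$ be a lift of $p$.

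\subsubsection*{Step 2: The planes}
For a simplicial complex $K'$, let $Z(K')$ be the union of the coordinate subspaces spanned by its simplices, inside the projective space on its vertices. The group $\Gamma$ acts on $Z(\widetilde K)$, freely away from $x$. Define
\[
\cZ_0:=[Z(\widetilde K)/\Gamma]\cup_{Z(L)}Z(K).
\]
By the \emph{planes}, \emph{lines} and \emph{vertices} of $\cZ_0$ we mean those given by simplices. We view them as schemes mapping to $\cZ_0$.

\subsubsection*{Step 3: The ruled surface}
Let $C=\PP^1$, and let $\lambda\subseteq\rho$ be a one-dimensional subspace with stabilizer $\{\pm1\}$. Compactify the total space of $\rho\otimes\cO_C(1)$ to a $\PP^2$-bundle, and let $E$ be the closure of $\lambda\otimes\cO_C(1)$. This is the first Hirzebruch surface. Its zero section $C$ has $C^2=1$, and its section at infinity $C_\infty$ is the only curve disjoint from $C$. Put $\widetilde E:=\bigcup_{\gamma\in\Gamma}\gamma E$.

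Let $\ell\subseteq E$ be the graph of a nonzero section of $\lambda\otimes\cO_C(1)$. It misses $C_\infty$ and meets $C$ in one point, which is also the only point where its translates meet. For every $\gamma$, identify $\gamma\ell$ equivariantly with the line from $x$ to $\gamma\tilde p$, so that $\ell\cap C=x$. Gluing $[\widetilde E/\Gamma]$ to $\cZ_0$ in this way gives $\cZ$; see \cite{Fer} for such pushouts.

\subsubsection*{Step 4: Three bundles}
Let $\cL$ be the line bundle which is the hyperplane bundle on $\cZ_0$ and the pullback of $\cO_C(1)$ on $\widetilde E$. The hyperplane bundle also glues to the tautological bundle on $\widetilde E$ that restricts to $\cO_E(C)$. The product of these two bundles is ample on each component. A power of it descends to an ample bundle on the coarse space, which we denote by $\cO(1)$.

The representation $\rho$ defines a rank two bundle $\cR$ on $[Z(\widetilde K)/\Gamma]\cup[\widetilde E/\Gamma]$. We extend it to $\cZ$, following \cite{Mat}. On the curve $Z(L)$ its determinant is trivial, and $\cR\otimes\cL^k$ is generated by three sections for $k\gg0$. There $\cR\otimes\cL^k$ is thus the cokernel of a map $\cL^{-2k}\to\cO^{\oplus3}$, given by three forms with no common zero. General extensions of these forms have no common zero on the surface $Z(K)$, so their cokernel gives the desired extension.

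\begin{remark}[Properties of $\cZ$]\label{rem:Z}
The following facts are read off from the construction.
\begin{enumerate}
\item The stabilizers are $\Gamma$ along $C$, $\{\pm1\}$ along $C_\infty$, and trivial elsewhere. They act on $\cR$ through $\rho$.
\item Van Kampen's theorem gives $\pi_1(\cZ_0)=\Gamma*_{\pi_1(L)}\pi_1(K)=\pi$. Since $\widetilde E$ and $\bigcup\gamma\ell$ are simply connected, also $\pi_1(\cZ)=\pi$. The stabilizers map to $\pi$ through $\iota$.
\item The tangent space is $\mathbf1\oplus\rho$ along $C\setminus\{x\}$ and $\mathbf1\oplus\mathrm{sign}$ along $C_\infty$. At most three branches meet along a line, so there it has dimension at most four away from the vertices. Outside $C$ and the lines, $\cZ$ is smooth.
\end{enumerate}
\end{remark}

The tangent spaces at the vertices may be large. We shrink them as follows.

\begin{proposition}[Pinching]\label{prop:pinch}
There is a finite morphism $\cZ\to\cZ^\flat$, bijective on points and on stabilizers and an isomorphism away from the vertices, such that:
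\begin{enumerate}
\item the tangent space of $\cZ^\flat$ at each vertex embeds equivariantly in $\tau$;
\item $\cL$, $\cO(1)$ and $\cR$ descend to $\cZ^\flat$, where $\cL$ has sections $y_0,y_1$ restricting to homogeneous coordinates on $C$ and on $C_\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose general linear forms $y_0,y_1$ on $\cZ_0$. Extend them over $\widetilde E$ using the isomorphism $\ell\to C$, and put $z=y_1/y_0$. Let $v$ be a vertex with stabilizer $\Gamma_v$. Choose a neighbourhood $[U/\Gamma_v]$ with $U$ affine, containing no other vertex, no pole of $z$, and no point of $C_\infty$. Let $u\colon U\to\rho\oplus\rho$ be a general equivariant map of large degree.

We claim that $(z,u)\colon U\to\tau$ is injective, and unramified away from $v$. The pairs of distinct points with the same value of $z$ form a set of dimension at most three, and no such pair lies in $C$. For each pair, equality of the values of $u$ imposes four conditions on $u$. For two points in one orbit this holds because $\Gamma$ acts freely on $\rho\setminus\{0\}$. Similarly, outside $C\cup\{v\}$ the tangent directions killed by $dz$ form a set of dimension at most three, and each imposes four conditions. At a point of the curve $C\setminus\{x\}$, the equivariant map $du\colon\rho\to\rho\oplus\rho$ fails to be injective in codimension two. This proves the claim.

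It follows that $\Spec\widehat\cO_{U,v}\to\Spec\widehat\cO_\tau$ is finite, and is a closed immersion away from the closed point. The image of $\widehat\cO_\tau$ in $\widehat\cO_{U,v}$ therefore has finite colength. Replace $\cO(U)$ by the subring of functions whose expansions lie in this image, and do the same at each vertex. The bundles descend by means of equivariant trivializations near the vertices. We use $y_0$ to trivialize $\cL$, so that $y_0$ and $y_1$ descend too.
\end{proof}

\subsection{Formal thickenings}

Let $\cY$ be $\cZ^\flat$, or a nilpotent thickening of it to which $\cO(1)$ and $\cR$ extend. Let $q$ be the map to the coarse space. For a coherent sheaf $\cG$, put
\[
\cG^\rho:=\operatorname{im}\bigl(\cR\otimes q^*q_*\mathcal Hom(\cR,\cG)\to\cG\bigr).
\]
This subsheaf equals $\cG$ away from $C\cup C_\infty$, and it is a quotient of $\cR(-m)^{\oplus r}$ for some $m$ and $r$.

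A \emph{presentation} of $\cY$ is a complex $[\cI\to\cF]$ in degrees $-1,0$, with $\cI$ coherent and $\cF$ a vector bundle, together with an isomorphism in the derived category with the truncated cotangent complex $\LL^{\geq-1}_\cY$. For example, an embedding in a smooth stack gives the presentation $[I/I^2\to\Omega|_\cY]$. We call a vector bundle \emph{admissible} if its fibres along $C\cup C_\infty$ are restrictions of $\mathbf1\oplus\rho^{\oplus k}$ for some $k$.

\begin{proposition}[Thickening]\label{prop:thicken}
Let $[\cI\to\cF]$ be a presentation of $\cY$ with $\cF$ admissible. Then $\cY$ is cut out by an ideal of definition $J$ in a smooth formal stack $\fX$ with admissible cotangent bundle, to which $\cO(1)$ and $\cR$ extend. If $\cI=\cI^\rho$, we may arrange that $J/J^2$ is a quotient of a sum of copies of $\cR(e)$, with $e$ as large as we like.
\end{proposition}

\begin{proof}
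Choose a surjection $\cE:=\cR(-m)^{\oplus r}\to\cI^\rho$. For $M\gg0$, three sections of $\cO(M)$ with no common zero make $\cE$ a subbundle of $\cN:=\cE(M)^{\oplus3}$. Form the pushouts
\[
\cJ:=(\cI\oplus\cN)/\cE,\qquad \cF':=(\cF\oplus\cN)/\cE .
\]
Then $[\cJ\to\cF']$ is a presentation, and $\cF'$ is admissible. The cokernel of $\cN\to\cJ$ is $\cI/\cI^\rho$, which is supported on $C\cup C_\infty$.

The map $\LL_\cY\to\cJ[1]$ defines a square-zero extension $\cY_2$ of $\cY$ by $\cJ$ \cite[III.1.2.3]{Ill}, and its conormal complex is $[\cJ\to\cF']$. \'Etale locally, functions whose differentials form a basis of $\cF'$ embed $\cY_2$ in a smooth scheme $P$. Let $I$ be the ideal of $\cY$ in $P$. The map $[I/I^2\to\Omega_P|_\cY]\to[\cJ\to\cF']$ is a quasi-isomorphism and is bijective in degree zero, so it is an isomorphism. Thus $\cY_2$ is locally $V(I^2)\subseteq P$.

Suppose that we have glued the schemes $V(I^j)$ to a stack $\cY_j$, for some $j\geq2$. By smoothness, each gluing isomorphism lifts locally to an isomorphism of the completions of the schemes $P$. The sheaves $I^j/I^{j+1}$ glue to a quotient $\cJ_j$ of $\Sym^j\cJ$. Put $\cT:=(\cF')^\vee$. The automorphisms of $V(I^{j+1})$ which are trivial on $V(I^j)$ form the sheaf $\cT\otimes\cJ_j$. Hence the obstruction to gluing the $V(I^{j+1})$ lies in $H^2(\cT\otimes\cJ_j)$. The obstructions to extending $\cR$ and $\cO(1)$ lie in $H^2(\mathcal End(\cR)\otimes\cJ_j)$ and its summand $H^2(\cJ_j)$, for $j\geq1$.

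Since $\dim\cY=2$, the functor $H^2$ is right exact and kills sheaves supported on curves. So it suffices to show that, for $M\gg0$,
\begin{equation}\label{eq:vanish}
H^2(\cT\otimes\cN^{\otimes j})=0\quad(j\geq2),\qquad
H^2(\mathcal End(\cR)\otimes\cN^{\otimes j})=0\quad(j\geq1).
\end{equation}
Fix a sum $\cG$ of tensor powers of $\cR$, including $\cO$, whose fibres contain all irreducible representations of the stabilizers. For $M\gg0$ the bundle $\cN\otimes\cG$ is a quotient of a sum of copies of $\cG$. By right exactness, \eqref{eq:vanish} then follows from the vanishing of
\[
H^2(\cT\otimes\cN^{\otimes2}\otimes\cG)\quad\text{and}\quad H^2(\mathcal End(\cR)\otimes\cN\otimes\cG).
\]
The second group vanishes by Serre's theorem. For the first, $\cT$ is an extension of $\cF^\vee$ by $\cE^\vee\otimes\cK$, where $\cK=\ker(\cO(-M)^{\oplus3}\to\cO)$. Serre's theorem handles $\cF^\vee$. Applied to the sequence
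\[
0\to\cK(2M)\to\cO(M)^{\oplus3}\to\cO(2M)\to0,
\]
tensored with the fixed bundle $\cE^\vee\otimes\cE^{\otimes2}\otimes\cG$, it handles the other term.

We take $\fX=\varinjlim\cY_j$. Then $J/J^2=\cJ$, and this is a quotient of $\cN$ when $\cI=\cI^\rho$.
\end{proof}

\subsection{Algebraization}\label{sec:artin}

We use the following results of Artin. Complete local rings are Noetherian with residue field $\Qbar$.
\begin{enumerate}
\item[(A1)] Let $\widehat X$ be a Noetherian formal scheme with an ideal of definition $I$ such that $V(I)$ is connected and proper. Suppose that $H^1(\cG\otimes\Sym^j(I/I^2))=0$ for each coherent $\cG$ on $V(I)$ and $j\gg0$. Then there is a formal modification $\widehat X\to\Spf A$ with $A$ a complete local ring \cite[Theorem 6.2]{Art70}.
\item[(A2)] A complete local domain which is regular away from its closed point is the completion of a variety $U$ at a point $o$ \cite[Theorem 3.8]{Art69}.
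\item[(A3)] A formal modification of this completion is induced by a proper morphism of algebraic spaces $X_U\to U$ which is an isomorphism away from $o$ \cite[Theorem 3.2]{Art70}.
\item[(A4)] Given a line bundle on the completion of $X_U$, there is, over an \'etale neighbourhood of $o$, a line bundle on $X_U$ with the same restriction to the fibre over $o$ \cite[Theorem 3.5]{Art69}.
\end{enumerate}

\section{Main results}

We keep $\pi$, $\iota$ and $\cZ$ from Section~\ref{sec:surface}. We first place $\cZ$ in a fivefold, and then compare the Galois covers of that fivefold with the finite quotients of $\pi$.

\begin{definition}[Realization]\label{def:realization}
A \emph{realization} of $\cZ$ is a projective fivefold $X$ with quotient singularities, together with a morphism onto a normal projective variety $X_0$, a point $o\in X_0$, and a finite morphism $\cZ\to\cX$, such that:
\begin{enumerate}
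\item $X_0\setminus\{o\}$ is smooth, and $X\to X_0$ is an isomorphism over it;
\item $\cZ$ maps bijectively onto the preimage of $o$, and the maps on stabilizers are bijective;
\item each stabilizer acts on the tangent space of $\cX$ by the restriction of $\tau$.
\end{enumerate}
\end{definition}

Every realization has the singularities listed in Theorem~\ref{thm:encoding}(1).

\begin{proposition}[Existence]\label{prop:exists}
The stack $\cZ$ has a realization.
\end{proposition}

\begin{proof}
\emph{Step 1: A first thickening.}
The sections $y_0,y_1$ map $\cZ^\flat$ to the Artin stack $[\A^2/\mathbb G_m]$. Pulling back the form $y_0\,dy_1-y_1\,dy_0$ gives a map $\cL^{-2}\to\LL^{\geq-1}_{\cZ^\flat}$. Along $C\cup C_\infty$ this form spans the invariant part of the cotangent space. So, by Remark~\ref{rem:Z}(3) and Proposition~\ref{prop:pinch}(1), it generates $\Omega_{\cZ^\flat}$ together with $\Omega_{\cZ^\flat}^\rho$.

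For $m\gg0$, choose a surjection $\cR(-m)^{\oplus r}\to\Omega^\rho_{\cZ^\flat}$. It lifts to $\LL^{\geq-1}_{\cZ^\flat}$, since the obstruction lies in a sum of copies of $H^2(\cR^\vee(m)\otimes\mathcal H^{-1}(\LL))=0$. The cone of
\[
\cF:=\cL^{-2}\oplus\cR(-m)^{\oplus r}\longrightarrow\LL^{\geq-1}_{\cZ^\flat}
\]
is then a sheaf in degree $-1$. This gives a presentation with $\cF$ admissible. Proposition~\ref{prop:thicken} provides a smooth formal stack $\fX_1$ in which $\cZ^\flat$ has ideal $J_1$.

\emph{Step 2: A negative thickening.}
In a local chart of $\fX_1$, admissibility shows that the stabilizer acts freely away from $C\cup C_\infty$. These curves lie in $\cZ^\flat$, so $J_1^\rho$ has the same radical as $J_1$. Thus $J_1^\rho$ defines a nilpotent thickening $\cY$ of $\cZ^\flat$. Its embedding in $\fX_1$ gives a presentation with $\cI=\cI^\rho$.

Apply Proposition~\ref{prop:thicken} again. We get a smooth formal stack $\fX$, of dimension $2k+1\geq5$, for which $J/J^2$ is a quotient of a sum of copies of $\cR(e)$. We take $e$ so large that $\cR(e-1)$ is ample, in the sense that a power of the tautological bundle on its projectivization descends to an ample bundle.

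For coherent $\cG$ on $\fX$, the module $\bigoplus_jJ^j\cG/J^{j+1}\cG$ is finitely generated over the symmetric algebra of an ample bundle. By Serre's theorem, for $m\gg0$ all its graded pieces have vanishing $H^1$ after twisting by $\cO(m)$. Hence $H^0(\cG(m))\to H^0((\cG/J\cG)(m))$ is surjective for $m\gg0$.

\emph{Step 3: Cutting down to dimension five.}
Let $s$ be a general section of $\cR(m)^{\oplus(k-2)}$ on $\fX$ which vanishes on $\cZ^\flat$, with $m\gg0$. By Step 2, its derivative at any given point $z$ can be an arbitrary equivariant map
\[
T_z\fX/T_z\cZ^\flat\longrightarrow\cR_z^{\oplus(k-2)}.
\]
The table gives the codimension of the non-surjective maps. It uses Remark~\ref{rem:Z}(3) and Proposition~\ref{prop:pinch}(1). At a point with trivial stabilizer the codimension is $6-\dim T_z\cZ^\flat$.
\[
\begin{array}{l|c|c|c}
\text{stratum}&\text{dimension}&T_z\cZ^\flat&\text{codimension}\\ \hline
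\text{vertices, including }x&0&\subseteq\tau&\geq1\\
\text{lines, minus the vertices}&1&\dim\leq4&\geq2\\
C\setminus\{x\}&1&\mathbf1\oplus\rho&2\\
C_\infty&1&\mathbf1\oplus\mathrm{sign}&4\\
\text{all other points}&2&\dim=2&4
\end{array}
\]
In each row the codimension exceeds the dimension, so $ds$ is surjective everywhere. Replace $\fX$ by the zero locus of $s$, and $J$ by its image. Now $\fX$ is smooth of dimension five, its stabilizers act through $\tau$, and $J/J^2$ is still a quotient of a sum of copies of $\cR(e)$.

\emph{Step 4: Algebraization.}
Let $q\colon\fX\to\widehat X$ be the coarse space. Put $I=q_*J^a$, with $a$ large and divisible enough that $I^2=q_*J^{2a}$. For $j\gg0$ the sheaf $q_*(J^j/J^{j+1})(-1)$ is globally generated and has no $H^1$, by ampleness. So $(I/I^2)(-1)$ is globally generated, and (A1) applies. It gives a formal modification $\widehat X\to\Spf A$. The ring $A$ is a domain. It is regular away from its closed point, because the complete local rings of $\widehat X$ are singular only along $C\cup C_\infty$.

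By (A2)--(A4), $\widehat X$ is the completion of a proper morphism $X_U\to U$ along the fibre over a point $o$, and $X_U$ has a line bundle which is ample on that fibre. After normalizing and shrinking $U$, this morphism is projective and is an isomorphism over the smooth variety $U\setminus\{o\}$. Compactify $U$ and resolve the singularities other than $o$. This gives $X_0$, and gluing in $X_U$ gives $X$. The relatively ample bundle extends, since $X_0\setminus\{o\}$ is smooth, so $X$ is projective.

Finally, $\fX$ is smooth and its stabilizers contain no reflections. It is therefore the completion of the canonical stack $\cX$, and $\cZ\to\cZ^\flat\to\cX$ is as required.
\end{proof}

\begin{proposition}[From covers to groups]\label{prop:necessary}
Let $X$ be a realization of $\cZ$. If $X=V/F$ with $V$ smooth, then $\pi$ has an action on a set of at most $|F|$ elements in which $\iota(\Gamma)$ acts nontrivially.
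\end{proposition}

\begin{proof}
Take $f\colon\cX'\to\cX$ and $B$ from Proposition~\ref{prop:intermediate}. For a curve or surface $S$ mapping to $\cZ$, a \emph{sheet} over $S$ is a connected component of $S':=S\times_\cX\cX'$. Call a sheet \emph{unramified} if it misses the preimage of $B$.

Let $(S,A)$ be either a plane with one of its lines, or the pair $(E,C)$. Let $A'$ be an unramified sheet over $A$, and let $S_1$ be an irreducible component of $S'$ meeting $A'$. By flatness, $S_1\to S$ is finite and surjective. Since $A$ is nef and big, its preimage in $S_1$ is connected, and so it lies in $A'$. By Proposition~\ref{prop:intermediate}(1), the preimage of $B$ in $S_1$ is then a union of curves whose images in $S$ miss $A$. If $S$ is a plane, there are no such curves, so $S_1$ is an unramified sheet. If $S=E$, they lie over $C_\infty$. In that case, over $E\setminus C_\infty$, the component $S_1$ is open and closed in $S'$ and misses $B$.

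By Proposition~\ref{prop:intermediate}(2), there is an unramified sheet over $C$. Let $x'$ be a point of it over $x$. Since $\ell$ misses $C_\infty$, the case $S=E$ shows that the sheet over $\ell$ through $x'$ is unramified.

Now let $z$ be a point of $\cZ_0$, where near $x$ we work in the chart $Z(\widetilde K)$, and let $z'$ lie over $z$. Each line or plane through $z$ has a unique sheet through $z'$. For a line contained in a plane, we have shown that one of the two sheets is unramified if and only if the other is. The links of the vertices are connected, including the link $\widetilde L$ of $x$. So either all the sheets through $z'$ are unramified, or none is.

Consequently the images of the unramified sheets over the planes form an open and closed substack of $\cZ_0\times_\cX\cX'$. This substack is a finite \'etale cover of $\cZ_0$ of degree at most $|F|$. It contains $x'$, whose stabilizer is $\{\pm1\}\neq\Gamma$. Its fibre over $x$ is the required $\pi$-set.
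\end{proof}

\begin{proposition}[From groups to covers]\label{prop:sufficient}
Suppose that $\pi$ has a finite quotient $H$ such that $\Gamma\to\pi\to H$ is injective. Then every realization $X$ of $\cZ$ is a global quotient.
\end{proposition}

\begin{proof}
\emph{Step 1: A local cover.}
By Remark~\ref{rem:Z}(2), $H$ defines a connected \'etale $H$-cover of $\cZ$ with trivial stabilizers. Finite \'etale covers are invariant under universal homeomorphisms, and they extend from a proper fibre to the henselization. So this cover extends to $\cX\times_{X_0}U$, for an affine \'etale neighbourhood $U$ of $o$ with a single point $o'$ over $o$. Its total space $\widetilde X$ is a smooth variety.

Let $\widetilde U$ be the normalization of $U$ in the function field of $\widetilde X$. It has one point over $o'$ and is \'etale elsewhere. By \'etale gluing \cite[Theorem C]{Ryd}, the stack $[\widetilde U/H]$ and the scheme $X_0\setminus\{o\}$ glue to a stack $\cX_0$ with coarse space $X_0$. Its only nontrivial stabilizer is $H$, at $o$.

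Call a coherent sheaf on $\cX_0$ \emph{good} if it is locally free at $o$, with fibre a sum of $a\geq1$ regular representations and $b\geq0$ trivial ones. We claim that there is a good vector bundle. Since $\cX_0$ may be singular at $o$, this needs an argument. We adapt those of \cite{Gab,dJ}, and prove by induction on $c$:
\begin{enumerate}
\item[$(*_c)$] For each finite set $T\subseteq X_0$, there is a good sheaf which is locally free on $T$ and outside a closed set of codimension at least $c$.
\end{enumerate}

\emph{Step 2: Proof of $(*_1)$.}
Let $\Spec A\subseteq X_0$ contain $T\cup\{o\}$. \'Etale maps are locally standard. So, after shrinking, $U$ is a principal open subset $D(g)$ of $Y:=\Spec A[t]/(h)$ for a monic polynomial $h$. Put $U':=D(g-g(o'))$. Then $Y=U\cup U'$, and $U\cap U'$ is an affine scheme with no point over $o$.

Let $\cW$ be the bundle on $[\widetilde U/H]$ given by the regular representation, so that $\cW^{\otimes2}\cong\cW^{\oplus|H|}$. The class $\xi=[\cW]-|H|$ in $K_0(U\cap U')$ is nilpotent and satisfies $\xi^2=-|H|\xi$. It is therefore torsion. By stability, some $\cW^{\oplus a}$ is trivial on $U\cap U'$. Glue it to a trivial bundle over $U'$, and push forward along the finite flat map $\cX_0\times_{X_0}Y\to\cX_0\times_{X_0}\Spec A$. Any coherent extension of the result to $\cX_0$ proves $(*_1)$.

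\emph{Step 3: $(*_c)$ implies $(*_{c+1})$.}
Choose $\cV_1$ as in $(*_c)$, and let $B_1$ be the locus where it is not locally free. Add to $T$ a point on each component of $B_1$, and choose $\cV_2$ for this larger set, with corresponding locus $B_2$. No codimension $c$ component of either locus is contained in the other. Let $r_i$ be the rank of $\cV_i$, and let $a_i,b_i$ be its multiplicities at $o$. For $m\gg0$, take a general map
\[
\varphi\colon\cV_1^{\oplus r_2}\oplus\cV_2^{\oplus r_1}\longrightarrow(\cV_1\otimes\cV_2)(m),
\]
where the twist is by an ample bundle on $X_0$.

At $o$, the source exceeds the target by $a_1a_2|H|$ regular representations and by $b_1r_2+b_2r_1-b_1b_2\geq0$ trivial ones. So $\varphi$ is surjective there, and $\ker\varphi$ is good. Outside $B_1\cup B_2\cup\{o\}$, the map $\varphi$ is surjective because the expected codimension of failure is $r_1r_2+1>5$.

On each codimension $c$ component of $B_1$, fix a point outside $B_2$. Near this point $\cV_1^{\oplus r_2}$ is isomorphic to the target. Being an isomorphism is an open condition, so $\varphi$ restricts to one, and $\ker\varphi\cong\cV_2^{\oplus r_1}$ is locally free there. The same holds with the indices exchanged. This proves $(*_{c+1})$.

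Taking $c=6$ gives a good vector bundle $\cV$. After adding a trivial summand if necessary, its rank $r$ is even.

\emph{Step 4: A family of hypersurfaces.}
We now work over $\C$. Choose $d\gg r$, and then $m\gg0$. A general section of $(\Sym^d\cV^\vee)(m)$ defines a family over $\cX_0$ of hypersurfaces of even dimension $r-2$.

The fibre $\cV_o$ is a permutation representation, so the Fermat form is $H$-invariant. Hence the member over $o$, a general invariant hypersurface, is smooth. No nontrivial element of $H$ acts on $\cV_o$ by a scalar. So $H$ acts faithfully on the top-degree holomorphic forms of this member, and thus on its middle cohomology.

We recall some standard singularity theory \cite{AGV,Loo84}. For large $d$, consider the forms with a prescribed collection of ADE singularities, of total Milnor number $\mu\leq5$. They form a smooth stratum of codimension $\mu$, and a transversal to it unfolds the singularities simultaneously and versally. The complement of these strata has codimension at least six. On the smooth fivefold $X_0\setminus\{o\}$, our general section avoids this complement and is transverse to the strata.

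Let $D\subseteq X_0$ be the locus of singular members, so $o\notin D$. Near a point of $D$, the pair $(X_0,D)$ is then analytically the product of a smooth germ with $\mathfrak h/W$ and its discriminant. Here $W$ is the product of the Weyl groups of the singularities, and $\mathfrak h$ is its reflection representation. The hypersurfaces have even dimension. By Picard--Lefschetz theory, the local monodromy on middle cohomology therefore factors through a faithful action of $W$.

\emph{Step 5: The global cover.}
Let $F$ be the image of $\pi_1(X_0\setminus(D\cup\{o\}))$ acting on middle cohomology with coefficients in $\mathbb Z/3$. Let $V$ be the normalization of $X$ in the corresponding $F$-cover, so that $X=V/F$.

By Minkowski's lemma, reduction modulo $3$ is injective on finite subgroups of $\GL_N(\mathbb Z)$. So the local monodromy groups $W$ and $H$ inject into $F$. Over a point of $D$, the variety $V$ is thus locally the product of $\mathfrak h$ with a smooth germ. Over a small neighbourhood of $o$, it is a disjoint union of copies of an open subset of $\widetilde X$. Elsewhere it is \'etale over a smooth variety. Hence $V$ is smooth.
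\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:encoding}]
Fix $\gamma\in\Gamma$ of order $5$. It normally generates $\Gamma$. Define
\[
\pi:=\langle\, G,\ \Gamma,\ s,\ t\mid \gamma=sws^{-1}\,twt^{-1}\,\rangle,
\]
with the evident map $\iota$. Let $X$ be a realization of the resulting stack $\cZ$. Then (1) holds.

Suppose that $X=V/F$. In the action given by Proposition~\ref{prop:necessary}, the element $\gamma$ acts nontrivially, and hence so does $w$. This proves (3) and one direction of (2).

Conversely, suppose that $w$ has order $k\geq2$ in a finite quotient $Q$ of $G$. The triangle group of type $(k,k,5)$ is residually finite. So some finite group $Q'$ contains elements $\alpha,\beta$ of order $k$ whose product has order $5$. Let each of $Q$, $Q'$ and $\Gamma$ act freely on one set of size $|Q|\,|Q'|\,|\Gamma|$. In such actions, elements of equal order give conjugate permutations. After conjugating the action of $Q'$, we may thus assume that $\alpha\beta=\gamma$. Now choose permutations $s$ and $t$ conjugating $w$ to $\alpha$ and $\beta$. This defines a finite quotient of $\pi$ into which $\Gamma$ injects, and Proposition~\ref{prop:sufficient} shows that $X$ is a global quotient.

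It remains to compute $X$. Steps 1--3 of Section~\ref{sec:surface} compute $\cZ$ from $(G,w)$. The data in Definition~\ref{def:realization} are specified by finitely many polynomials over $\Qbar$, if we describe stacks and their morphisms by \'etale groupoids of affine schemes. The conditions imposed on these data can be checked by Gr\"obner basis computations. We enumerate all such data until we find a realization. This search stops by Proposition~\ref{prop:exists}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
If $X$ is a global quotient, so is $X\times\PP^{n-5}$. Conversely, if $X\times\PP^{n-5}=V/F$, then a general fibre of $V\to\PP^{n-5}$ is smooth, and $X$ is the quotient of one of its components by its stabilizer. Now take the group $G$ of \cite[Theorem 2.1]{BW}. An algorithm as in the statement, applied to $X_{G,w}\times\PP^{n-5}$, would decide whether $w$ survives in a finite quotient of $G$. This is impossible.
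\end{proof}

\begin{example}
Let $G=\langle g\mid g^2\rangle$. Then $X_{G,g}$ is a global quotient and $X_{G,1}$ is not. The two fivefolds have isomorphic singular loci and the same \'etale local singularities.
\end{example}

\begin{corollary}\label{cor:bounds}
Consider projective fivefolds over $\Qbar$ with the singularities of Theorem~\ref{thm:encoding}(1), given by their equations.
\begin{enumerate}
\item Those which are not global quotients do not form a recursively enumerable set.
\item There is no computable function $N(X)$ on these fivefolds such that each global quotient $X$ can be written as $V/F$ with $V$ smooth and $|F|\leq N(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $G$ as in the previous proof. The words which die in all finite quotients of $G$ do not form a recursively enumerable set, and this gives (1). Given a function as in (2), Theorem~\ref{thm:encoding}(3) would let us decide whether $w$ survives, by listing the actions of $G$ on sets of size at most $N(X_{G,w})$.
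\end{proof}

\end{document}
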